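\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\qed}{\mbox{}\hfill\rule{3mm}{3mm}\par\medskip}
\title{On the Zeros of Eigenspinors and the Multiplicity of Eigenvalues on Surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Cheng's theorem [Ch] bounds the multiplicities of the Laplace eigenvalues $0=\mu_0<\mu_1\le\mu_2\le\dots$ of a closed surface independently of the metric. For an oriented surface of genus $p\ge2$ the bound was improved by Besson [Be], and in 1987 by Nadirashvili [Na], to
\[ \mult(\mu_k)\le 4p+2k-1 . \]
S\'evennec [Se] later proved $\mult(\mu_1)\le 2p+3$. All these proofs study nodal lines. S\'evennec's argument is special to the first eigenvalue, and for $k\ge 2$ we know of no general bound better than Nadirashvili's.

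An eigenfunction $u$ is also one half of a spinor field. Suitably scaled, the pair $(u,\bar\partial u)$ is a section of $\Lambda^0\oplus\Lambda^{0,1}$ that solves a Dirac equation
\[ D(\varphi)=\lambda\varphi . \]
The multiplicity problem therefore makes sense for every Dirac operator on a surface, in particular for that of a spin structure. Its eigenspinors have isolated zeros, so there are no nodal domains to count. Hitchin [Hi] bounded the dimension of its kernel. For $\lambda\neq0$ the known bounds on the multiplicity [FLPP] and on the number of zeros [Am] grow with $\lambda^2\,\mathrm{vol}(M^2)$, which is unbounded even for the first eigenvalue of $S^2$. Dahl [Da] conjectured that multiplicities can be prescribed freely, subject to algebraic and index constraints; his results and those of [No] concern dimension at least three. Whether Cheng's theorem has a counterpart for the Dirac operator of a surface appears to have remained open. Recent work on its spectrum, such as [Ma], concerns the size of the eigenvalues.

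We solve this problem, and we extend S\'evennec's bound to all Laplace eigenvalues of an oriented surface. If $\lambda_k$ is the $k$-th positive Dirac eigenvalue, counted over the quaternions, then for every metric
\[ \mult(\lambda_k)\le p+2k , \qquad\qquad \mult(\mu_k)\le 2p+2k+1 \quad (p\neq1). \]

We start from Friedrich's description [Fr] of eigenspinors as Weierstra{\ss} data. An eigenspinor $\varphi$ without zeros defines a surface in $\R^3$ with metric $|\varphi|^4g$ and mean curvature $\lambda/|\varphi|^2$, and zeros correspond to branch points. Weierstra{\ss} data can be multiplied by a meromorphic function $q$ without changing the Gau{\ss} map. If the zeros of $\varphi$ absorb the poles of $q$, the product $\psi$ is not an eigenspinor, but it satisfies
\[ |D(\psi)|=\lambda\,|\psi| \]
pointwise. This forces $\psi$ to have a component in the lower eigenspaces, and linear algebra gives the bounds. Meromorphic functions were used as test functions by Yang and Yau [YY], and the divisors of solutions of Dirac equations are a basic tool in [FLPP].

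On $S^2$ it follows that the first eigenspinor is unique and has no zeros, for every metric. Absence of zeros was known for generic metrics [He] and for $\lambda^2\,\mathrm{vol}<8\pi$ [Am]. Friedrich's construction thus always applies, and we show that the resulting sphere bounds an immersed ball. This solves the problem of prescribing a positive mean curvature half-density (see [Ka]) for such spheres, and it determines the homotopy type of the space they form.

\section{The Product of an Eigenspinor and a Meromorphic Function.}

Let $(M^2,g)$ be a closed, connected, oriented surface of genus $p$, regarded as a Riemann surface. Fix a holomorphic line bundle $L$ with a Hermitian metric, and put
\[ S^+=L,\qquad S^-=\Lambda^{0,1}\otimes L,\qquad D=\sqrt2\,(\bar\partial+\bar\partial^*) . \]
The operator $D$ interchanges $S^+$ and $S^-$, so its spectrum is symmetric. If $L$ is the trivial Hermitian bundle, $D^2$ is the Laplacian on $S^+$. If $L$ is a square root of the canonical bundle with the metric induced by $g$, then $D$ is the Dirac operator of the corresponding spin structure [Hi]. Dimensions are complex unless we say otherwise.

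Fix an eigenvalue $\lambda>0$ and set
\[ E=\ker(D-\lambda),\qquad F=\bigoplus_{|\mu|<\lambda}\ker(D-\mu). \]
Let $\Pi$ be the $L^2$-orthogonal projection onto $F$. Since $F$ is a sum of eigenspaces of $D^2$, it splits as $F^+\oplus F^-$, and $\Pi(\varphi^\pm)=0$ for $\varphi\in E$.

In a conformal coordinate $z$ and local frames of $S^\pm$, an element $\varphi=(u,v)$ of $E$ solves a system
\begin{equation}
\partial_{\bar z}u=A_{11}u+A_{12}v,\qquad \partial_z v=A_{21}u+A_{22}v
\end{equation}
with smooth coefficients. By strong unique continuation, $\varphi\neq0$ has a finite order $n$ at $z=0$. The right-hand sides of (1) are then $O(|z|^n)$, so Taylor's formula gives
\begin{equation}
u=c_1z^n+O(|z|^{n+1}),\qquad v=c_2\bar z^n+O(|z|^{n+1}),\qquad (c_1,c_2)\neq0,
\end{equation}
with smooth remainders. Hence the zeros of $\varphi$ form a divisor $(\varphi)$.

For an effective divisor $Z$, let $E(Z)$ consist of $0$ and all $\varphi\in E$ with $(\varphi)\ge Z$. Let $s_Z$ be a holomorphic section of $\mathcal O(Z)$ with divisor $Z$. By (2), for $\varphi\in E(Z)$ the quotient
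\[ \varphi_Z=(\varphi^+/s_Z,\ \varphi^-/\bar s_Z) \]
extends across $Z$ as a Lipschitz section of a bundle of rank two.

{\bf Proposition 1:} {\it
\begin{itemize}
\item[a.)] $E(Z+x)$ is the kernel of the evaluation $\varphi\mapsto\varphi_Z(x)$ on $E(Z)$. In particular, $\dim E(Z)\ge\dim E-2\deg Z$.
\item[b.)] Suppose that $Z_j\to Z$, $\varphi_j\in E(Z_j)$ and $\varphi_j\to\varphi$. Then $\varphi\in E(Z)$. If $s_{Z_j}$ and $s_Z$ are represented locally by monic polynomials, then $(\varphi_j)_{Z_j}\to\varphi_Z$ locally uniformly.
\end{itemize}}

{\bf Proof:} Part a.) follows from (2). For b.) take a coordinate disc $|z|\le r$ that meets $Z$ at most in its centre. Let $P_j\to P$ be the monic polynomials that define $Z_j$ and $Z$ in this disc. The Lipschitz map $w_j=(u_j/P_j,\ \bar v_j/P_j)$ satisfies, by (1),
\[ |\partial_{\bar z}w_j|\le C|w_j| , \]
where $C$ depends neither on $j$ nor on small $r$. Write $w_j$ as the sum of a holomorphic map and the Cauchy transform of $\partial_{\bar z}w_j$. The transform is bounded by $2rC\sup|w_j|$, so the maximum principle gives
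\[ \sup_{|z|\le r}|w_j|\le\sup_{|z|=r}|w_j|+4rC\sup_{|z|\le r}|w_j| . \]
On the circle the $w_j$ converge. If $4rC<1$, they are therefore uniformly bounded on the disc, and the same decomposition shows that they are locally equicontinuous. Every limit $w$ is continuous and satisfies $Pw=(u,\bar v)$. This proves both claims. \qed

For a complex function $q$ we define
\[ q\bullet\varphi=q\,\varphi^++\bar q\,\varphi^- . \]
This is complex linear in $\varphi$, and $|q\bullet\varphi|=|q||\varphi|$. The Leibniz rule reads
\begin{equation}
D(q\bullet\varphi)=\bar q\bullet D(\varphi)+R_q\varphi,\qquad |R_q\varphi|=\sqrt2\,|\bar\partial q|\,|\varphi| .
\end{equation}
Here $R_q/\sqrt2$ is exterior multiplication by $\bar\partial q$ on $S^+$ and minus its adjoint on $S^-$.

Let $\mathcal L(Z)$ be the space of meromorphic functions whose poles are bounded by $Z$. Take $q\in\mathcal L(Z)$ and $\varphi\in E(Z)$. The section $qs_Z$ is holomorphic, so $q\bullet\varphi$ is Lipschitz and lies in the domain $H^1$ of $D$. By (3),
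\begin{equation}
D(q\bullet\varphi)=\lambda\,\bar q\bullet\varphi
\end{equation}
away from $Z$. This identity has the following consequence.

{\bf Proposition 2:} {\it Let $0\neq\varphi\in E(Z)$, and let $q\in\mathcal L(Z)$ be non-constant. Then $\Pi(q\bullet\varphi)\neq0$.}

{\bf Proof:} Put $\psi=q\bullet\varphi$. By (4) we have $|D(\psi)|=\lambda|\psi|$ almost everywhere. The components $\psi_\mu$ of $\psi$ in the eigenspaces of $D$ therefore satisfy
\[ \sum_\mu(\mu^2-\lambda^2)\,\|\psi_\mu\|^2=0 . \]
If $\Pi(\psi)=0$, no term is negative, and hence $D^2(\psi)=\lambda^2\psi$. On the other hand, (3) and (4) give, away from $Z$,
\[ D^2(\psi)=\lambda D(\bar q\bullet\varphi)=\lambda^2\psi+\lambda R_{\bar q}\,\varphi . \]
Thus $|\partial q|\,|\varphi|=0$. The zeros of $\varphi$ are isolated, so $q$ is constant, a contradiction. \qed

\section{Estimates for the Dimension of an Eigenspace.}

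Denote by $d$ the gonality of $M^2$, that is, the least degree of a non-constant meromorphic function. We use the existence theorem of Brill--Noether theory [ACGH, Ch.~V]. It says that the classes of divisors $Z$ of degree $e$ with $\dim\mathcal L(Z)\ge2$ form a variety $W^1_e$, which is non-empty and of dimension at least $2e-p-2$ whenever $0\le 2e-p-2\le p$. In particular,
\begin{equation}
d\le\Big[\frac{p+3}2\Big].
\end{equation}

{\bf Proposition 3:} {\it
\begin{itemize}
\item[a.)] $\dim E\le 2d+\dim F$.
\item[b.)] Every $0\ne\varphi\in E$ has at most $p+\dim F$ zeros, counted with their orders.
\end{itemize}}

{\bf Proof:} Choose $q$ of degree $d$, and let $Z$ be its divisor of poles. By Proposition 2 the linear map $\varphi\mapsto\Pi(q\bullet\varphi)$ embeds $E(Z)$ into $F$. Proposition 1 now gives a.).

For b.) fix $\varphi$ and put $Z=(\varphi)$. The real linear map $q\mapsto\Pi(q\bullet\varphi)$ from $\mathcal L(Z)$ to $F$ has the constants as its kernel. Hence $\dim\mathcal L(Z)\le1+\dim F$. The Riemann--Roch theorem gives $\dim\mathcal L(Z)\ge\deg Z-p+1$. \qed

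In odd genus the divisors of degree $(p+3)/2$ with $\dim\mathcal L\geq 2$ move in a larger family. Comparing Chern numbers along it gains one more dimension.

{\bf Proposition 4:} {\it Suppose that $L$ is trivial, that $p\ge3$ is odd and that $d=(p+3)/2$. Then $\dim E\le 2d+\dim F-1$.}

{\bf Proof:} Fix $x_0\in M^2$. Every class in $W^1_d$ contains an effective divisor through $x_0$, and $\dim W^1_d\ge1$. Hence the algebraic set
\[ \{(z_2,\dots,z_d):\ \dim\mathcal L(x_0+z_2+\dots+z_d)\ge2\}\subset (M^2)^{d-1} \]
contains an irreducible curve. Its normalization is a compact Riemann surface $Y$ with holomorphic maps $z_1\equiv x_0,z_2,\dots,z_d:Y\to M^2$. The sum $n$ of their degrees is positive.

Put $Z_j=z_1+\dots+z_j$ and $Z=Z_d$. Let $\mathcal N_j$ be the line bundle on $Y\times M^2$ defined by the sum of the graphs of $z_1,\dots,z_j$, with $\mathcal N_0$ trivial. We use its canonical section as $s_{Z_j}$.

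Since $d$ is the gonality, $\mathcal L(Z-x_0)=\C$ and $\dim\mathcal L(Z)=2$ at every point of $Y$. The spaces $H^0(\mathcal O(Z))$ thus form a holomorphic vector bundle over $Y$. Dividing by the section $s_Z$ gives a line bundle $\tau$ with fibres $\mathcal L(Z)/\C$. Evaluation at $x_0$ identifies $\tau$ with the restriction of $\mathcal N_d$ to $Y\times\{x_0\}$. Therefore $\deg\tau=n$.

Assume now that $\dim E=2d+\dim F$. By Proposition 2, $\dim E(Z)\le\dim F$. Together with Proposition 1a this forces $\dim E(Z_j)=\dim E-2j$ for all $j$, at every point of $Y$. By Proposition 1b, the $E(Z_j)$ are then continuous subbundles of the trivial bundle $Y\times E$. We compute the degree of $E(Z)$ in two ways.

Evaluation of $\varphi_{Z_{j-1}}$ at $z_j$ is a continuous bundle isomorphism
\[ E(Z_{j-1})/E(Z_j)\;\cong\;\big(S^+\otimes\mathcal N_{j-1}^{-1}\big)_{z_j}\oplus\big(S^-\otimes\overline{\mathcal N}_{j-1}^{\,-1}\big)_{z_j}. \]
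The contributions of $\mathcal N_{j-1}$ and of its conjugate to the degree cancel. Since $\deg S^+=0$ and $\deg S^-=2-2p$, the quotient has degree $(2-2p)\deg z_j$. Summing over $j$, we find
\[ \deg E(Z)=(2p-2)\,n . \]

On the other hand, $\Pi(q\varphi^+)\in F^+$ and $\Pi(\bar q\varphi^-)\in F^-$ depend only on the class of $q$ in $\tau$. They define a bundle map
\[ E(Z)\longrightarrow(\tau^*\otimes F^+)\oplus(\bar\tau^*\otimes F^-) . \]
It is continuous by Proposition 1b and injective by Proposition 2. The ranks agree, so it is an isomorphism. Now $\dim F^+-\dim F^-$ is the index $1-p$ of $\bar\partial$. Consequently
\[ \deg E(Z)=(p-1)\,n . \]
The two values differ, because $p>1$ and $n>0$. \qed

\section{Mean Convex Immersions that Bound a 3-Manifold.}

We call an immersion $f:S^2\to\R^3$ {\it mean convex} if its mean curvature vector has no zeros. We write this vector as $H\nu$, where $\nu$ is a unit normal and $H=\frac12(k_1+k_2)>0$. Let $g_0$ be the Euclidean metric. The metric $H^2f^*g_0$ does not change when $f$ is composed with a similarity.

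We recall the spinor representation [Fr, Theorems 1 and 2] in the form we need. Let $g=\rho^2|dz|^2$ be a metric on $S^2$, and write a spinor field as $\varphi=(a\sqrt{dz},\bar b\sqrt{d\bar z})$. The equation $D(\varphi)=\lambda\varphi$ becomes
\[ 2\,\partial_{\bar z}a=\lambda\rho\,\bar b,\qquad 2\,\partial_{\bar z}b=-\lambda\rho\,\bar a . \]
It implies that the integral
\begin{equation}
f_\varphi=\mathrm{Re}\int\big(a^2-b^2,\ i(a^2+b^2),\ 2ab\big)\,dz
\end{equation}
is independent of the path. If $\lambda>0$ and $\varphi$ has no zeros, $f_\varphi$ is a mean convex immersion with
\[ f_\varphi^*g_0=|\varphi|^4g,\qquad H=\lambda/|\varphi|^2,\qquad H^2f_\varphi^*g_0=\lambda^2g . \]
Multiplying $\varphi$ by a non-zero quaternion changes $f_\varphi$ by a similarity. Conversely, let $f$ be mean convex with $H^2f^*g_0=\lambda^2g$. The restriction of a parallel spinor of $\R^3$ then yields a solution of $D(\varphi)=\lambda\varphi$ such that $f=\pm f_\varphi$ up to a translation. In this notation the product of Section 2 replaces $(a,b)$ by $(qa,qb)$.

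We say that $f$ {\it bounds} the compact connected 3-manifold $B$ if $\partial B=S^2$ and $f$ extends to an immersion $\Phi:B\to\R^3$. We give $B$ the flat metric $\Phi^*g_0$. The inner normal of $B$ is then $\nu$. Indeed, this holds at a point where $|\Phi|$ is maximal, and $\partial B$ is connected.

The next two propositions are of a familiar kind; compare [Ho] for the first and [CR] for deformation arguments like the second. We include the proofs.

{\bf Proposition 5:} {\it Suppose that the mean convex immersion $f$ bounds $B$, and that $|k_1|,|k_2|\le\Lambda$. Then the inner normal geodesics define a collar $S^2\times[0,1/\Lambda)\subset B$, on which $\Phi(x,s)=f(x)+s\nu(x)$.}

{\bf Proof:} Let $\ell$ be the distance from $\partial B$ to its cut locus. The normal geodesics define a collar of width $\ell$. Assume that $\ell<1/\Lambda$. A nearest cut point $y$ is then not a focal point, so it is reached at time $\ell$ from two different points $x_1,x_2\in\partial B$.

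Small neighbourhoods of $x_1$ and $x_2$ have smooth parallel surfaces at distance $\ell$, and both pass through $y$. Their mean curvatures at $y$, with respect to $\nu(x_i)$, satisfy
\[ H_i=\frac12\sum_{j=1}^2\frac{k_j(x_i)}{1-\ell k_j(x_i)}\ge H(x_i)>0 . \]
Near $y$ the part of the collar belonging to $x_i$ fills the side of the $i$-th surface opposite to $\nu(x_i)$. These two parts are disjoint, so $\nu(x_2)=-\nu(x_1)$. Moreover, written as graphs in the direction $\nu(x_1)$, the two surfaces satisfy $u_1\le u_2$, with equality at $y$. Hence
\[ H_1+H_2=\tfrac12\sum_{j=1}^2\partial_j^2(u_1-u_2)\le0 \]
at $y$, a contradiction. \qed

{\bf Proposition 6:} {\it Let $f_t$, $0\le t\le1$, be a path of mean convex immersions, continuous in the $C^\infty$-topology. If $f_0$ bounds $B$, so does $f_1$.}

{\bf Proof:} Let $\Lambda$ bound the principal curvatures of all $f_t$, and put $\varepsilon=1/(2\Lambda)$. Choose a smooth function $\chi$ on $[0,\varepsilon]$ that equals $1$ near $0$ and vanishes near $\varepsilon$. On $S^2\times[0,\varepsilon]$ consider the maps
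\[ \Phi_{t,t'}(x,s)=f_t(x)+s\nu_t(x)+\chi(s)\big(f_{t'}(x)-f_t(x)\big) . \]
They are immersions for $t'=t$. By compactness there is $\delta>0$ such that they are immersions whenever $|t'-t|\le\delta$. If $\Phi$ extends $f_t$, Proposition 5 allows us to replace $\Phi$ on the collar by $\Phi_{t,t'}$. The result is an immersion of $B$ that extends $f_{t'}$. Finitely many such steps lead from $t=0$ to $t=1$. \qed

We shall also need the following theorem of Hijazi and Montiel [HM]. Let $B$ be a compact connected spin 3-manifold of non-negative scalar curvature, whose boundary has induced metric $g_\partial$ and mean curvature $H>0$ with respect to the inner normal. Then
\begin{equation}
|\lambda|\ge1\quad\mbox{for every Dirac eigenvalue $\lambda$ of }(\partial B,\,H^2g_\partial).
\end{equation}

\section{The Laplace Spectrum, the Dirac Spectrum and the Space of Mean Convex Spheres.}

First let $L$ be trivial. The positive eigenvalues of $D$ are the numbers $\sqrt{\mu_k}$, $k\ge1$, with the multiplicities of the $\mu_k$. The kernel consists of the constants and the harmonic $(0,1)$-forms. For $\lambda=\sqrt{\mu_k}$ we therefore have
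\[ \dim F\le 1+p+2(k-1), \]
and Proposition 3 gives $\mult(\mu_k)\le2d+p+2k-1$. If $d\le(p+2)/2$, the right-hand side is at most $2p+2k+1$. By (5), the only other case is $p$ odd and $d=(p+3)/2$. For $p\ge3$, Proposition 4 gives the same bound in that case. We have proved

{\bf Theorem 1:} {\it Let $(M^2,g)$ be a closed, connected, oriented surface of genus $p$ and gonality $d$. For every $k\ge1$ the Laplace eigenvalue $\mu_k$ satisfies
\[ \mult(\mu_k)\le 2d+p+2k-1 . \]
If $p\neq1$, then
\[ \mult(\mu_k)\le 2p+2k+1 . \]}
\qed

Now let $D$ be the Dirac operator of a spin structure. Its eigenspaces are quaternionic vector spaces. We list its positive eigenvalues $\lambda_1\le\lambda_2\le\dots$ according to their quaternionic multiplicities, and we put $h=\dim_{\mathbb H}\ker D$. Hitchin [Hi] showed that $h\le[(p+1)/2]$, so (5) gives $d+h\le p+2$. For $\lambda=\lambda_k$ we have $\dim E=2\mult(\lambda_k)$ and $\dim F\le2h+4(k-1)$. Proposition 3 now yields

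{\bf Theorem 2:} {\it On a closed connected spin surface of genus $p$, with any metric,
\[ \mult(\lambda_k)\le d+h+2k-2\le p+2k . \]
An eigenspinor for $\lambda_k$ has at most $p+2h+4(k-1)$ zeros, counted with their orders. In particular, for every metric on $S^2$ the eigenvalue $\lambda_1$ is simple and its eigenspinors have no zeros.}
\qed

Denote by $\mathcal A$ the space of all mean convex immersions $S^2\to\R^3$ that bound some compact 3-manifold, with the $C^\infty$-topology. It contains all mean convex embeddings. Let $\mathrm{Sim}$ be the group of similarities of $\R^3$, and let $\mathcal M$ be the space of metrics of area $4\pi$ on $S^2$.

{\bf Theorem 3:} {\it
\begin{itemize}
\item[a.)] For every metric $g$ on $S^2$ there is an $f\in\mathcal A$, unique up to similarity, such that $H^2f^*g_0$ is a constant multiple of $g$. The constant is $\lambda_1(g)^2$. The immersion is given by (6) with a first eigenspinor, and it bounds the ball.
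\item[b.)] $\mathcal A$ is homeomorphic to $\mathrm{Sim}\times\mathcal M$. The space $\mathcal A/\mathrm{Diff}(S^2)$ of unparametrized spheres is weakly contractible.
\end{itemize}}

{\bf Proof:} Fix $x_0\in S^2$ and a basis $v_1,v_2$ of $T_{x_0}S^2$. Call a mean convex immersion $f$ normalized if
\[ f(x_0)=0,\quad df(v_1)=e_1,\quad df(v_2)\in\R e_1+\R_{>0}\,e_2,\quad \nu(x_0)=e_3 . \]
For each $f$ exactly one similarity normalizes it, and this similarity depends continuously on $f$.

By Theorem 2 the first eigenspinors of $g$ determine a single normalized mean convex immersion $f_g$. We claim that $f_g$ depends continuously on $g$. Identify the spinor bundles of different metrics as in [BG]. The coefficients of $D$ then depend continuously on $g$. Since $\ker D=0$ and $\lambda_1$ is simple for all $g$, perturbation theory and elliptic regularity provide, locally in $g$, a $C^\infty$-continuous choice of first eigenspinor. The claim follows from (6).

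The round metric $g_{can}$ has $\lambda_1=1$, so $f_{g_{can}}$ is similar to the standard embedding $\iota$. Apply Proposition 6 to the immersions belonging to the metrics $(1-t)g_{can}+tg$. It shows that $f_g$ bounds the ball.

Conversely, let $f\in\mathcal A$ satisfy $H^2f^*g_0=c^2g$ with $c>0$. Then $f=\pm f_\varphi$ up to a translation, where $D(\varphi)=c\varphi$. The manifold bounded by $f$ is flat and parallelizable, so (7) gives $\lambda_1(g)\ge c$. Hence $c=\lambda_1(g)$, and $f$ is similar to $f_g$. This proves a.).

By a.), the map $(T,g)\mapsto T\circ f_g$ is a continuous bijection from $\mathrm{Sim}\times\mathcal M$ to $\mathcal A$. Its inverse is given by the normalizing similarity and by the rescaled metric $H^2f^*g_0$, so it is continuous too. The space $\mathcal M$ is contractible, and $\mathrm{Sim}$ retracts onto $O(3)$. Therefore the map $O(3)\to\mathcal A$, $T\mapsto T\circ\iota=\iota\circ T$, is a homotopy equivalence. By Smale's theorem [Sm], so is the inclusion $O(3)\to\mathrm{Diff}(S^2)$. Thus the orbit map $\mathrm{Diff}(S^2)\to\mathcal A$ through $\iota$ is a homotopy equivalence.

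The group $\mathrm{Diff}(S^2)$ acts freely on $\mathcal A$. Indeed, if $f\circ\phi=f$, then $\phi$ is an isometry of $f^*g_0$ that preserves the orientation defined by $\nu$. It therefore has a fixed point. Near that point it is the identity, because $f$ is locally injective, and so $\phi=\mathrm{id}$. By [CMM], the immersions with trivial stabilizer form a principal bundle over their quotient by the diffeomorphism group. The exact homotopy sequence of $\mathcal A\to\mathcal A/\mathrm{Diff}(S^2)$ now proves b.). \qed

{\bf Remark 1:} For $k=1$ the first inequalities of Theorems 1 and 2 are sharp in genus $0$ and $1$. The round sphere and the hexagonal flat torus have $\mult(\mu_1)=3$ and $6$. The square flat torus with the spin structure that is antiperiodic in both directions has $\mult(\lambda_1)=2$. The hexagonal one with the trivial spin structure has $\mult(\lambda_1)=3$. If $d\le p/2$, Theorem 1 also improves S\'evennec's bound for $\mu_1$. For example, every metric in a hyperelliptic conformal class has $\mult(\mu_1)\le p+5$.

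{\bf Remark 2:} Theorem 3 shows that inequality (7) is attained for every metric $g$ on $S^2$. The largest $c$ for which $c^2g=H^2g_\partial$ on the boundary of some $B$ as in (7) is $\lambda_1(g)$, and a flat ball realizes it. It also gives a spectral test: a mean convex sphere $f$ bounds a 3-manifold if and only if $\lambda_1(H^2f^*g_0)=1$.

{\bf Remark 3:} We do not claim that Theorems 1 and 2 are sharp for large $p$ or $k$. Theorem 1 concerns the Laplacian of an oriented surface, whereas [Na] and [Se] also allow a potential and non-orientable surfaces. Buzano, Haslhofer and Hershkovits [BHH] proved by mean curvature flow that the space of {\it embedded} mean convex spheres is connected. Theorem 3 determines all homotopy groups of the larger space of spheres that bound an immersed ball. It does not decide whether the embedded space is contractible, since our deformation need not preserve embeddedness.

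\end{document}
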